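\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\mh}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sec}{\mathrm{Sec}}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator*{\colim}{colim}

\title{Algebraic $K$-theory of Iwahori--Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The Iwahori--Hecke algebra $\mc H(W,q)$ of a Coxeter system $(W,S)$ is obtained from the group algebra by deforming the relations $s^2=1$ to $(T_s-q_s)(T_s+1)=0$. For infinite $W$ the algebra really changes with $q$, and one would like to know which of its invariants do not. For affine Weyl groups this is the theme of Solleveld's thesis \cite{Sol1}. It conjectures that periodic cyclic homology, and the $K$-theory of the $C^*$-completion, are the same for all positive labels. This has since been confirmed, see \cite{Sol2}.

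There is a simple reason to expect such rigidity. Call $J\subset S$ spherical if $W_J$ is finite. The subalgebras $\mc H(W_J,q)$ with $J$ spherical are rigid as long as they are semisimple, and one hopes that the invariants of $\mc H(W,q)$ can be glued together from theirs. In this paper we prove that for algebraic $K$-theory, which makes sense over every coefficient ring. The precise question is whether the assembly map
\begin{equation}\label{eq:1.1}
\hocolim_{J\text{ spherical}} K(\mc H(W_J,q))\longrightarrow K(\mc H(W,q))
\end{equation}
is an equivalence of spectra. Nil-groups obstruct this when the algebras on the left are not regular. In that case one asks the same for Weibel's homotopy $K$-theory $KH$. The situation so far is as follows.

\begin{description}
\item[1)] Trivial labels.\\
For $q=1$ this is a case of the Farrell--Jones conjecture, proved for CAT(0)-groups by Bartels and L\"uck \cite{BaLu2} and by Wegner \cite{Weg}.

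\item[2)] Amalgamated products.\\
When $W$ is built from finite parabolic subgroups by amalgamation, one can use the Mayer--Vietoris sequences of \cite{Wal,BaLu1}. This says nothing about an irreducible affine Weyl group with $|S|\geq 3$.

\item[3)] Labels that come from a group.\\
For Hecke algebras of reductive $p$-adic groups, Dat \cite{Dat} determined $K_0$ rationally and Bartels and L\"uck \cite{BaLu3} established an assembly theorem. They extended it to completed Kac--Moody groups in \cite{BaLu4}. These are the closest results to ours. The proofs of Bartels and L\"uck need a group acting on a building, so they concern special Coxeter groups and labels that are prime powers.

\item[4)] General labels.\\
Here the results known to us are about other invariants: cyclic homology and topological $K$-theory in the affine case \cite{BaNi,Sol1,Sol2}, topological $K$-theory in the right-angled case \cite{RaSk}, and cocenters in Kac--Moody type \cite{HeSc}.
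\end{description}

We settle the question for all Coxeter groups of finite rank, all invertible labels and all coefficient rings. This includes the exceptional labels, such as roots of unity, that were set aside in \cite{Sol1}. To cover all affine Hecke algebras we allow an extra group $\Omega$ of diagram automorphisms. The source of \eqref{eq:1.1} then also involves the finite subgroups of $\Omega$, see \eqref{eq:3.1}.

\begin{thm}\label{thm:1.1}
Let $(W,S)$ be a Coxeter system with $S$ finite, and let $\Omega$ be a finitely generated virtually abelian group acting on it. Let $R$ be a ring with central units $q_s$ $(s\in S)$, such that $q_s=q_t$ when $s$ and $t$ are conjugate in $W\rtimes\Omega$.
\begin{enumerate}
\item The assembly map for $KH(\mc H_R(W,q)\rtimes\Omega)$ is an equivalence.
\item Suppose that $\mc H_R(W_J,q)\rtimes\Omega'$ is regular for every spherical $J$ and every finite subgroup $\Omega'\subset\Omega$ stabilizing $J$. Then the assembly map for $K(\mc H_R(W,q)\rtimes\Omega)$ is an equivalence.
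\end{enumerate}
\end{thm}

From this we obtain an algebraic counterpart of the conjectures of \cite{Sol1}, in a much wider setting.

\begin{cor}\label{cor:1.2}
Let $R=\mh C$ and suppose that $\mc H(W_J,q)$ is semisimple for all spherical $J$, as happens for instance when all $q_s>0$. Put $\mc H=\mc H(W,q)\rtimes\Omega$.
\begin{enumerate}
\item $K_n(\mc H)=0$ for $n<0$, and $K_0(\mc H)$ is the colimit of the representation groups of the finite dimensional algebras $\mc H(W_J,q)\rtimes\Omega'$.
\item $K_0(\mc H)\cong K_0(\mh C[W\rtimes\Omega])$.
\item $K_*(\mc H;\mh Z/m)\cong K_*(\mh C[W\rtimes\Omega];\mh Z/m)$ for every $m\geq 2$.
\end{enumerate}
\end{cor}

We do not prove that the higher $K$-groups with integral coefficients are independent of $q$, and we make no claims about $C^*$-completions.

The proof deduces Theorem \ref{thm:1.1} from case 1), without using a building. We consider sheaves on the Tits cone that are constructible with respect to finitely many walls, and we let the Hecke algebra act on them. The resulting category has two properties:
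\begin{description}
\item[a)] it contains the perfect complexes over the Hecke algebra as a retract;
\item[b)] it has a finite filtration whose subquotients are crossed products by the \emph{undeformed} group $W$.
\end{description}
The Farrell--Jones conjecture with coefficients applies to every subquotient, and a retract of an equivalence is an equivalence.

Several ingredients have precursors. Property a) plays the role of the transfer over a contractible compactification in proofs of the Farrell--Jones conjecture, cf.\ \cite{BaLu2}. The compactification implicit in our sheaves is close to the one in \cite{CaLe}. Klisse \cite{Kli} observed that Hecke algebras embed in the crossed product of $W$ with functions on its boundary, which corresponds to the case $n=0$ of Proposition \ref{prop:4.1}. The elements $T_aT_b^{-1}$ used below are the Mikado braids of \cite{DiGo}. A similar twist occurs in the Opdam--Reeder resolution \cite[Section 3.2]{Sol1}.

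The paper is arranged as follows. Section 2 is about $K$-theory and does not involve Hecke algebras. In Section 3 we decompose the Hecke algebra along the faces of the Tits cone. Section 4 treats the crossed products of b). In Section 5 we construct the category of sheaves and prove Theorem \ref{thm:1.1}. Section 6 deals with deformations of the labels, and Section 7 contains some calculations.

\section{$K$-theory and assembly maps}

We collect two formal lemmas and the form of the Farrell--Jones conjecture that we need.

Let $k$ be a commutative ring. We work with small $k$-linear dg categories up to Morita equivalence \cite{Kel}. An algebra with local units is identified with its category of perfect complexes of left modules. A sequence $\mc C'\to\mc C\to\mc C''$ is exact if it is Morita equivalent to the inclusion of a thick subcategory followed by the Verdier quotient.

Throughout, $E$ is a functor from such categories to spectra that preserves filtered colimits and sends exact sequences to cofibre sequences. For a $k$-algebra $R$ we have the examples
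\begin{equation}\label{eq:2.1}
E(\mc C)=K(\mc C\otimes^L_kR),\qquad E(\mc C)=KH(\mc C\otimes^L_kR).
\end{equation}
Here $K$ is nonconnective $K$-theory \cite{Schl}, and $KH(-)$ is the realization of $K(-\otimes\mh Z[\Delta^\bullet])$ \cite{Wei}. All algebras to which we apply \eqref{eq:2.1} are flat over $k$. Crossed products by a group preserve exact sequences and Morita equivalences.

\begin{lem}\label{lem:2.1}
Let $F:\mc C\to\mc C'$ be a functor of pretriangulated categories and let $U:D(\mc C')\to D(\mc C)$ be restriction of dg modules. Suppose that $UF(G)=\colim_\Lambda M_\Lambda G$ for a directed system of exact functors $M_\Lambda:\mc C\to\mc C$. Let $\mc T\subset\mc C$ be a thick subcategory stable under all $M_\Lambda$, and let $\mc T'$ be the thick subcategory generated by $F(\mc T)$. Then
\[
\Hom^*_{\mc C'/\mc T'}(FG,FG')\cong\colim_\Lambda\Hom^*_{\mc C/\mc T}(G,M_\Lambda G').
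\]
\end{lem}
\emph{Proof.}
In $D(\mc C')$ there is a triangle $Y'\to FG'\to Y''$, with $Y'$ in the localizing subcategory generated by $\mc T'$ and $Y''$ right orthogonal to $\mc T'$. By \cite{Nee} the left hand side equals $\Hom^*(FG,Y'')=\Hom^*(G,UY'')$.

Since $U$ preserves colimits and the $M_\Lambda$ preserve $\mc T$, the object $UY'$ lies in the localizing subcategory generated by $\mc T$. By adjunction $UY''$ is right orthogonal to $\mc T$. Hence $UY''$ is the localization of $UFG'$ away from $\mc T$. This localization commutes with colimits and $G$ is compact, which gives the right hand side. $\qquad\Box$
\\[2mm]

Let a group $N$ act on a poset $Q$, and let $C=(C_x)_{x\in Q}$ be an $N$-equivariant diagram of categories. Define a category $\mc O_N(Q)$ as follows. Its objects are pairs $(L,x)$ with $L\subset N$ a finite subgroup and $x\in Q^L$. The morphisms $(L,x)\to(L',x')$ are the cosets $L'\gamma$ with $\gamma L\gamma^{-1}\subset L'$ and $\gamma x\leq x'$. We put
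\[
\mh E_N(Q;C)=\hocolim_{(L,x)\in\mc O_N(Q)}E(C_x\rtimes L).
\]
As usual $C_x\rtimes L$ is made functorial by means of the transport groupoid of $N/L$, see \cite{DaLu}. For trivial $N$ this is the homotopy colimit over $Q$. When $Q$ is a point, it is the source of the assembly map for the family of finite subgroups:
\begin{equation}\label{eq:2.2}
\mh E_N(\mathrm{pt};C)\longrightarrow E(C\rtimes N).
\end{equation}

\begin{lem}\label{lem:2.2}
\begin{enumerate}
\item Let $\tau:Q\to Q'$ be a map of $N$-posets. Suppose that $\{x\in Q^L:\tau(x)\geq x'\}$ is contractible for every object $(L,x')$ of $\mc O_N(Q')$. Then $\mh E_N(Q;\tau^*C)\simeq\mh E_N(Q';C)$ for every diagram $C$ on $Q'$.
\item Let $N\subset\Gamma$, let $Q$ be a $\Gamma$-poset and let $Q_0\subset Q$ be an $N$-stable upper set. For an $N$-equivariant diagram of algebras $C$ on $Q_0$, let $(\mathrm{Ind}\,C)_x$ be the direct sum of the $C_{\gamma^{-1}x}$ over all $\gamma\in\Gamma/N$ with $\gamma^{-1}x\in Q_0$. Then $\mh E_N(Q_0;C)\simeq\mh E_\Gamma(Q;\mathrm{Ind}\,C)$.
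\end{enumerate}
\end{lem}
\emph{Proof.}
1. The comma category under $(L,x')$ is equivalent to the poset of pairs $(L',x)$ with $L'\supset L$ finite, $x\in Q^{L'}$ and $\tau(x)\geq x'$. The map $(L',x)\mapsto(L,x)$ is a deformation retraction onto the given contractible poset. So $\mc O_N(Q)\to\mc O_N(Q')$ is homotopy cofinal.

2. We compute the left Kan extension along $\mc O_N(Q_0)\to\mc O_\Gamma(Q)$. The comma category over $(L,x)$ has one component for every double coset $L\gamma N$ with $\gamma^{-1}x\in Q_0$. That component has the terminal object $(N\cap\gamma^{-1}L\gamma,\gamma^{-1}x)$. So the Kan extension has the value
\[
\bigoplus\nolimits_{L\gamma N}E\big(C_{\gamma^{-1}x}\rtimes(N\cap\gamma^{-1}L\gamma)\big).
\]
By Morita invariance this is $E((\mathrm{Ind}\,C)_x\rtimes L)$. $\qquad\Box$
\\[2mm]

A ring is called regular (respectively regular coherent) if it is Noetherian (respectively coherent) and every finitely presented module has a finite projective resolution. We require this on both sides. A CAT(0)-group is a group that acts properly, cocompactly and isometrically on a finite dimensional CAT(0)-space.

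\begin{thm}\label{thm:2.3}
Let $N$ be a subgroup of a CAT(0)-group, acting on a unital ring $C$.
\begin{enumerate}
\item The map \eqref{eq:2.2} is an equivalence for $KH$.
\item It is an equivalence for $K$ if $(C\rtimes L)[\mh Z^m]$ is regular coherent for all finite $L\subset N$ and all $m\geq0$.
\end{enumerate}
\end{thm}
\emph{Proof.}
The $K$-theoretic assembly map for the family of virtually cyclic subgroups is an equivalence, with arbitrary coefficients. For CAT(0)-groups this is \cite{BaLu2,Weg}, and it passes to subgroups by \cite{BaRe}. Applying it to the rings $C[\Delta^p]$ gives the same for $KH$.

By the transitivity principle it remains to treat an infinite virtually cyclic group $N$. Then $C\rtimes N$ is a twisted Laurent extension of $C\rtimes L$, or an amalgamated product over $C\rtimes L$, for some finite $L$. The cofibre of \eqref{eq:2.2} consists of Waldhausen's Nil-spectra of $C\rtimes L$. These disappear in $KH$ \cite{BaLu1}. For $K$ they vanish by \cite[Theorem 4]{Wal}, where the Laurent variables take care of the negative degrees. $\qquad\Box$

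\section{Iwahori--Hecke algebras}

We set up the algebras and their assembly map. Then we show that every face of the Tits cone determines a direct sum decomposition of the Hecke algebra. For generalities on Coxeter groups see \cite{Hum,Dav}.

Let $W$, $S$ and $\Omega$ be as in Theorem \ref{thm:1.1} and put $\Gamma=W\rtimes\Omega$. This is a CAT(0)-group: it acts on the product of the Davis complex of $W$ and a Euclidean space on which $\Omega$ acts properly and cocompactly.

From now on $k=\mh Z[q_s^{\pm1}:s\in S]$, with one variable for each $\Gamma$-conjugacy class of simple reflections. The Hecke algebra $H$ has a $k$-basis $\{T_w:w\in W\}$, with
\[
T_vT_w=T_{vw}\ \text{ if }\ \ell(vw)=\ell(v)+\ell(w),\qquad T_s=q_sT_s^{-1}+(q_s-1).
\]
Thus $\mc H_R(W,q)=H\otimes_kR$. We write $H_J$ for the span of $\{T_w:w\in W_J\}$. The letter $\Lambda$ always denotes a finite lower set for the Bruhat order, and $H_\Lambda$ is the span of $\{T_w:w\in\Lambda\}$.

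Let $\mc J$ be the poset of spherical subsets of $S$. An $\Omega$-equivariant diagram $C$ on $\mc J\cup\{S\}$ has an assembly map
\begin{equation}\label{eq:3.1}
\mh E_\Omega(\mc J;C)\longrightarrow E(C_S\rtimes\Omega).
\end{equation}
We say that $C$ \emph{assembles} if \eqref{eq:3.1} is an equivalence. Theorem \ref{thm:1.1} asserts that $J\mapsto H_J$ assembles, for the functors \eqref{eq:2.1}. Clearly a retract of a diagram that assembles also assembles. If two terms in an exact sequence of diagrams assemble, then so does the third.

Let $\Phi=\Phi^+\cup\Phi^-$ be the root system of $W$. For $J\subset S$ we put $\Delta_J=\{\alpha_s:s\in J\}$ and $\Phi_J=W_J\Delta_J$. Let $X$ be the interior of the Tits cone. It is an open convex set on which $\Gamma$ acts linearly, and the walls form a locally finite arrangement in it.

The faces of this arrangement are identified with the cosets $x=wW_I$, $I\in\mc J$. We call $I$ the type of $x$. The codimension of $x$ is $|I|$, and $\Phi_x$ is the set of roots that vanish on $x$. Let $P$ be the set of faces and $P^n$ the set of faces of codimension $n$. We order $P$ by inclusion of cosets, so $x'\leq x$ means that $x$ lies in the closure of $x'$. The chambers are the elements of $W$, and $x_J$ denotes the face $W_J$.

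\begin{lem}\label{lem:3.1}
For a $\Gamma$-equivariant diagram of algebras $C$ on $P$ we have
\[
\mh E_\Omega(\mc J;J\mapsto C_{x_J}\rtimes W_J)\simeq\mh E_\Gamma(P;C).
\]
\end{lem}
\emph{Proof.}
Consider the functor $\mc O_\Omega(\mc J)\to\mc O_\Gamma(P)$ that sends $(\Omega',J)$ to $(W_J\rtimes\Omega',x_J)$. Every object of $\mc O_\Gamma(P)$ is isomorphic to some $(L,x_I)$. Let $\bar L$ be the image of $L$ in $\Omega$. A morphism $(L,x_I)\to(W_J\rtimes\Omega',x_J)$ amounts to a coset $\Omega'\omega$ with $\omega(I)\subset J$ and $\omega\bar L\omega^{-1}\subset\Omega'$. So our functor has the left adjoint $(L,x_I)\mapsto(\bar L,I)$, and is therefore homotopy cofinal. $\qquad\Box$
\\[2mm]

Let $g(x)$ be the shortest element of the coset $x$. For faces $x,y$ of the same type $I$ we define
\[
H(x,y)=T_{g(x)}H_IT_{g(y)}^{-1}\subset H,\qquad H_\Lambda(x,y)=H_\Lambda\cap H(x,y).
\]
For faces of different types we put $H(x,y)=0$. Notice that $1\in H(x,x)$ and $H(x,y)H(y,z)\subset H(x,z)$.

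\begin{lem}\label{lem:3.2}
Let $x\in P$.
\begin{enumerate}
\item $H_\Lambda=\bigoplus_yH_\Lambda(x,y)$, and the summands are free $k$-modules.
\item If $x'\leq x$ and $y\in Wx$, then $H_\Lambda(x,y)=\bigoplus_{y'\leq y}H_\Lambda(x',y')$.
\item Let $w$ be maximal in $\Lambda$. The image of $H_\Lambda(x,y)$ in $H_\Lambda/H_{\Lambda\setminus\{w\}}=kT_w$ is everything if $y=w^{-1}x$, and is zero otherwise.
\end{enumerate}
\end{lem}
\emph{Proof.}
Fix a chamber $a\in x$, where for part 2 we take $a\in x'$. Put $b_w=T_aT_{w^{-1}a}^{-1}$. For any chamber $c$ we have $T_cT_{sc}^{-1}=T_s^{\pm1}$. So for a reduced expression $w=s_1\cdots s_r$ we get
\[
b_w=T_{s_1}^{\pm1}\cdots T_{s_r}^{\pm1}\ \in\ k^\times T_w+\sum\nolimits_{v<w}kT_v.
\]
Hence $\{b_w:w\in\Lambda\}$ is a basis of $H_\Lambda$.

If $x$ has type $I$, then $T_aH_I=T_{g(x)}H_I$, and the $T_u^{-1}$ with $u\in W_I$ form a basis of $H_I$. Therefore $H(x,y)$ has the basis
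\[
\{T_aT_c^{-1}:c\in y\}=\{b_w:w^{-1}x=y\}.
\]
All three statements follow from these two bases. $\qquad\Box$
\\[2mm]

Thus for every face $x$ we can write $h\in H$ uniquely as $\sum_yh_{x,y}$ with $h_{x,y}\in H(x,y)$. For fixed $n$ this gives a matrix $[h]=(h_{x,y})_{x,y\in P^n}$ with finite rows. The inclusion $H(x,y)H(y,z)\subset H(x,z)$ shows that $[hh']=[h][h']$.

\section{Crossed products}

Here we study the algebras that will appear as subquotients in Section 5. They contain the Hecke algebra in the form of the matrices $[h]$. Nevertheless they turn out to be Morita equivalent to ordinary crossed products by $W$. The integer $n\geq0$ is fixed in this section.

A finite set of walls $\mf a$ divides $X$ into finitely many convex pieces, which we call its \emph{cells}. A cell $f$ of codimension $n$ contains faces from $P^n$, and these all have the same stabilizer in $W$. Let $1_f:P^n\to k$ be the indicator function of the set of these faces. Let $A^n$ be the span of all such $1_f$, for all finite $\mf a$. It is a commutative algebra with local units, which we regard as an algebra of diagonal matrices. For $J\subset S$ we define
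\[
B_J^n=\mathrm{span}\{\phi[h]:\phi\in A^n,\ h\in H_J\}.
\]

Let $\mf D$ be the $\Gamma$-set of all sets of roots $\Delta=w\Delta_I$, with $w\in W$, $I\in\mc J$ and $|I|=n$. Every $\Delta\in\mf D$ is a simple system of a finite root system $\Phi_\Delta$, with reflection group $W_\Delta$. We attach to it the following objects:
\begin{itemize}
\item the Hecke algebra $H_\Delta$ of $W_\Delta$, with generators $T_\alpha$ $(\alpha\in\Delta)$ and the labels $q_s$ of the corresponding conjugacy classes;
\item the set $Y_\Delta\subset P^n$ of faces $x$ with $\Phi_x=\Phi_\Delta$;
\item the unital algebra $A_\Delta$ of functions in $A^n$ that are supported on $Y_\Delta$;
\item the stabilizer $N_\Delta$ of $\Delta$ in $\Gamma$.
\end{itemize}
We call $\Delta$ positive if $\Delta\subset\Phi^+$. A face $x\in P^n$ of type $I$ lies in $Y_\Delta$ for exactly one positive $\Delta$, namely $g(x)\Delta_I$. So $A^n$ is the direct sum of the $A_\Delta$ with $\Delta$ positive.

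The group $\Gamma$ acts on the algebra
\[
D=\bigoplus\nolimits_{\Delta\in\mf D}A_\Delta\otimes H_\Delta.
\]
Write $P_\Delta$ for the set of faces on which all $\alpha\in\Delta$ are $\geq0$. It is an upper set in $P$. The subalgebras
\[
D_x=\bigoplus\nolimits_{\Delta\,:\,x\in P_\Delta}A_\Delta\otimes H_{\Delta\cap\Phi_x}\qquad(x\in P)
\]
form a $\Gamma$-equivariant diagram on $P$. We abbreviate $D_J=D_{x_J}$ and $D_S=D$. Thus $D_J$ is the sum of the $A_\Delta\otimes H_{\Delta\cap\Phi_J}$ with $\Delta\subset\Phi^+\cup\Phi_J$. Finally, let $e$ be the idempotent multiplier of $D$ that projects onto the summands with $\Delta$ positive.

\begin{prop}\label{prop:4.1}
For $J\in\mc J\cup\{S\}$ the space $B^n_J$ is an algebra, isomorphic to $e(D_J\rtimes W_J)e$. The resulting maps $B^n_J\to D_J\rtimes W_J$ are Morita equivalences, and they form a morphism of $\Omega$-equivariant diagrams.
\end{prop}
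\emph{Proof.}
Write $C_J=e(D_J\rtimes W_J)e$. It is spanned by the elements $(\phi\otimes h)u$ with $\phi\in A_\Delta$, $h\in H_{\Delta\cap\Phi_J}$ and $u\in W_J$, where both $\Delta$ and $u^{-1}\Delta$ are positive.

First we realize $C_J$ by matrices. For $x\in Y_\Delta$ of type $I$, the bijection $g(x):\Delta_I\to\Delta$ gives an isomorphism $\iota_x:H_I\to H_\Delta$. As $u^{-1}\Delta$ is positive, $g(u^{-1}x)=u^{-1}g(x)$. We send $(\phi\otimes h)u$ to the matrix with entries
\[
\phi(x)\,T_{g(x)}\,\iota_x^{-1}(h)\,T_{g(u^{-1}x)}^{-1}\quad\text{at }(x,u^{-1}x),\qquad x\in Y_\Delta,
\]
and zero elsewhere. This map is multiplicative because $\iota_x=u\circ\iota_{u^{-1}x}$. It is injective because the position $(x,y)$ determines $u=g(x)g(y)^{-1}$. It is also $\Omega$-equivariant and compatible with varying $J$.

Now let $s\in J$ and $x\in P^n$. If $sx\neq x$, then $g(sx)=sg(x)$, and $T_{g(x)}T_{g(sx)}^{-1}$ equals $T_s$ or $T_s^{-1}$ according as $\alpha_s$ is negative or positive on $x$. If $sx=x$, then $sg(x)=g(x)s'$ for some $s'$ in the type of $x$, and $T_s=T_{g(x)}T_{s'}T_{g(x)}^{-1}$. So for a cell $f$ of codimension $n$ on which $\alpha_s$ has constant sign we find
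\begin{equation}\label{eq:4.1}
1_f[T_s]=\begin{cases}
1_f\,s&\text{if }\alpha_s<0\text{ on }f,\\
q_s1_f\,s+(q_s-1)1_f&\text{if }\alpha_s>0\text{ on }f,\\
1_f\otimes T_{\alpha_s}&\text{if }\alpha_s=0\text{ on }f.
\end{cases}
\end{equation}
Such $1_f$ span $A^n$. Hence $A^n[T_s]\subset C_J$, and since $C_J$ has local units in $A^n$, it follows that $B^n_J\subset C_J$. From \eqref{eq:4.1} we also see that $A^n[T_s]A^n\subset A^n[T_s]+A^n$. With induction on the length this shows that $B_J^n$ is an algebra.

By \eqref{eq:4.1}, $B^n_J$ contains $1_fs$ whenever $s\in J$ and $\alpha_s$ does not vanish identically on $f$. It contains $1_f\otimes T_{\alpha_s}$ when $\alpha_s$ does vanish on $f$. We claim that these elements and $A^n$ generate $C_J$.

Suppose that $\Delta$ and $u^{-1}\Delta$ are positive, and let $u=s_1\cdots s_r\in W_J$ be reduced. Then all $(s_1\cdots s_i)^{-1}\Delta$ are positive, so $1_fu$ is a product of generators of the first kind.

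Next let $\alpha\in\Delta\cap\Phi_J$, with $\Delta$ positive and $\alpha$ not simple. Choose $s\in J$ such that $\alpha$ and $\alpha_s$ have positive inner product. Then $s\alpha$ has smaller depth than $\alpha$. Distinct elements of $\Delta$ have nonpositive inner product, so $\alpha_s\notin\Delta$ and $s\Delta$ is positive. Now
\[
1_f\otimes T_\alpha=(1_fs)(1_{sf}\otimes T_{s\alpha})(1_{sf}s),
\]
and induction on the depth finishes the proof of the claim. Thus $B^n_J=C_J$.

It remains to see that the corner $C_J$ is full. Let $\Delta\subset\Phi^+\cup\Phi_J$. If $\alpha\in\Delta$ is negative, then $s_\alpha\in W_J$, and the simple system $s_\alpha\Delta$ of $\Phi_\Delta$ is one step closer to the positive one. Repeating this, we see that $\Delta$ is $W_J$-conjugate to a positive system. $\qquad\Box$

\begin{prop}\label{prop:4.2}
The assembly map \eqref{eq:3.1} of $J\mapsto B^n_J$ is equivalent to the direct sum, over $\Delta\in\Gamma\backslash\mf D$, of the assembly maps
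\begin{equation}\label{eq:4.2}
\mh E_{N_\Delta}(\mathrm{pt};A_\Delta\otimes H_\Delta)\longrightarrow E\big((A_\Delta\otimes H_\Delta)\rtimes N_\Delta\big).
\end{equation}
\end{prop}
\emph{Proof.}
By Proposition \ref{prop:4.1} and Lemma \ref{lem:3.1} we are dealing with the map $\mh E_\Gamma(P;D_\bullet)\to E(D\rtimes\Gamma)$. Its target is the sum of the targets of \eqref{eq:4.2}. By Lemma \ref{lem:2.2}.2 its source is
\[
\bigoplus\nolimits_{\Delta\in\Gamma\backslash\mf D}\mh E_{N_\Delta}\big(P_\Delta;\,x\mapsto A_\Delta\otimes H_{\tau(x)}\big),\qquad\tau(x)=\Delta\cap\Phi_x.
\]
Here $\tau$ is an $N_\Delta$-map from $P_\Delta$ to the poset $2^\Delta$ of subsets of $\Delta$.

We check that $\tau$ satisfies the condition of Lemma \ref{lem:2.2}.1. Let $L\subset N_\Delta$ be finite and let $\Delta'\subset\Delta$ be $L$-stable. A face is $L$-stable if and only if it contains an $L$-fixed point. So $\{x\in P_\Delta^L:\tau(x)\supset\Delta'\}$ is the poset of faces that meet
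\[
Y=\{p\in X^L:\alpha(p)\geq0\ \forall\alpha\in\Delta,\ \alpha(p)=0\ \forall\alpha\in\Delta'\}.
\]
The set $Y$ is convex. It is nonempty because the finite group $LW_\Delta$ fixes the barycenter of any of its orbits in $X$. The open stars of these faces meet $Y$ in nonempty convex sets, so the poset is weakly equivalent to $Y$, and hence contractible.

The inclusion of the largest element $\{\Delta\}\to2^\Delta$ also satisfies the condition of Lemma \ref{lem:2.2}.1. Therefore
\[
\mh E_{N_\Delta}(P_\Delta;A_\Delta\otimes H_{\tau(\bullet)})\simeq\mh E_{N_\Delta}(2^\Delta;A_\Delta\otimes H_\bullet)\simeq\mh E_{N_\Delta}(\mathrm{pt};A_\Delta\otimes H_\Delta).
\]
All these equivalences are induced by inclusions of subalgebras of $D\rtimes\Gamma$, so they commute with the maps to $E(D\rtimes\Gamma)$. $\qquad\Box$
\\[2mm]

For $K$-theory we need a regularity statement. Notice that it does not require the orders of the finite subgroups of $W$ to be invertible in $R$.

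\begin{lem}\label{lem:4.3}
Assume the hypothesis of Theorem \ref{thm:1.1}.2. For every finite $L\subset N_\Delta$ and every $m\geq0$, the ring $\big((A_\Delta\otimes H_\Delta\otimes R)\rtimes L\big)[\mh Z^m]$ is regular coherent.
\end{lem}
\emph{Proof.}
Choose a point $p\in X$ fixed by $LW_\Delta$. Let $\mf a$ be a finite $L$-stable set of walls that contains all walls through $p$. Let $A_{\mf a}\subset A_\Delta$ be the span of the $1_f$, where $f$ runs over the cells of $\mf a$ that meet $Y_\Delta$. Then $(A_{\mf a}\otimes H_\Delta\otimes R)\rtimes L$ is a finite product of matrix rings over the rings $(H_\Delta\otimes R)\rtimes L_f$, where $L_f$ is the stabilizer of $f$.

The cell $f$ lies in one cell of the arrangement of walls through $p$. That cell contains a unique face $x$ with $p\in\bar x$, and $x\in Y_\Delta$. Hence $L_f$ stabilizes $x$. Pick $w\in W$ with $wx_I=x$ and $w\Delta_I=\Delta$. Then $\Omega'=w^{-1}L_fw$ stabilizes both $x_I$ and $\Delta_I$, so it is a finite subgroup of $\Omega$ that stabilizes $I$. Thus
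\[
(H_\Delta\otimes R)\rtimes L_f\cong(H_I\otimes R)\rtimes\Omega'.
\]
This ring is regular by assumption, and so are its Laurent extensions.

For $\mf a\subset\mf a'$ the algebra $A_{\mf a'}$ is projective over $A_{\mf a}$. So the ring in the lemma is a filtered colimit of regular rings along flat maps. Such a ring is regular coherent. $\qquad\Box$

\section{Constructible sheaves on the Tits cone}

Now we build the category announced in the introduction. It links the diagram $J\mapsto H_J$ to the diagrams of the previous section.

A sheaf of $k$-modules on $X$ that is constant on every face is the same as a collection of modules $G_x$ $(x\in P)$ with compatible maps $G_x\to G_{x'}$ for $x'\leq x$. For a finite set of walls $\mf a$, let $\mc S_{\mf a}$ be the category of sheaves with finitely generated stalks that are constant on every cell of $\mf a$. It is closed under extensions. Since the cells and their open stars are convex, $\mc S_{\mf a}$ is the category of representations of the finite poset of cells. We put
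\[
\mc S=\bigcup\nolimits_{\mf a}\mc S_{\mf a},\qquad\text{so that}\qquad D^b(\mc S)=\colim\nolimits_{\mf a}D^b(\mc S_{\mf a}).
\]
For a locally closed union of cells $Y\subset X$, we denote by $k_Y$ the constant sheaf on $Y$, extended by zero. Let $\mc S^n\subset\mc S$ be the Serre subcategory of sheaves that vanish on all faces of codimension $<n$. Then $\mc S^0=\mc S$, and $\mc S^n=0$ for $n>|S|$.

For $G\in\mc S$ we define a sheaf $M_\Lambda G$ by
\[
(M_\Lambda G)_x=\bigoplus\nolimits_yH_\Lambda(x,y)\otimes_kG_y.
\]
For $x'\leq x$ the restriction map sends $h\otimes\xi\in H_\Lambda(x,y)\otimes G_y$ to $\sum_{y'\leq y}h_{x',y'}\otimes\xi|_{y'}$. By Lemma \ref{lem:3.2}.2 this is well-defined and transitive.

\begin{lem}\label{lem:5.1}
\begin{enumerate}
\item $M_\Lambda$ is an exact functor $\mc S\to\mc S$, and it preserves every $\mc S^n$.
\item $M_\Lambda k_X$ is the constant sheaf with stalk $H_\Lambda$.
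\item $M_{\{1\}}$ is the identity. If $H_\Lambda H_{\Lambda'}\subset H_{\Lambda''}$, then multiplication in $H$ gives a natural transformation $M_\Lambda M_{\Lambda'}\to M_{\Lambda''}$. These transformations are associative and unital.
\end{enumerate}
\end{lem}
\emph{Proof.}
Exactness and part 2 follow from Lemma \ref{lem:3.2}.1. Let $w$ be maximal in $\Lambda$. By Lemma \ref{lem:3.2}.3 there is an exact sequence
\[
0\to M_{\Lambda\setminus\{w\}}G\to M_\Lambda G\to w_*G\to0,\qquad(w_*G)_x=G_{w^{-1}x}.
\]
So $M_\Lambda G$ is an iterated extension of finitely many translates of $G$. This proves part 1.

In part 3 the map is $h\otimes h'\otimes\xi\mapsto hh'\otimes\xi$. It commutes with the restriction maps because $(hh')_{x',z'}=\sum_{y'}h_{x',y'}h'_{y',z'}$. $\qquad\Box$
\\[2mm]

For $J\subset S$ let $\mc S_J$ be the additive category with the same objects as $\mc S$, and with
\[
\Hom_{\mc S_J}(G,G')=\colim_{\Lambda\subset W_J}\Hom_{\mc S}(G,M_\Lambda G').
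\]
The composite of $\phi:G\to M_\Lambda G'$ and $\psi:G'\to M_{\Lambda'}G''$ is $M_\Lambda(\psi)\circ\phi$, followed by multiplication. These categories form an $\Omega$-equivariant diagram.

Let $\mc C$ and $\mc C_J$ be the dg categories of bounded complexes over $\mc S$ and over $\mc S_J$, with the obvious functor $F:\mc C\to\mc C_J$. Let $\mc T^n\subset\mc C$ consist of the complexes with cohomology in $\mc S^n$, and let $\mc T^n_J\subset\mc C_J$ be the thick subcategory generated by $F(\mc T^n)$. For $n>|S|$ the category $\mc T^n$ consists of the acyclic complexes, and we denote it by $\mc T^\infty$. By the definition of $\mc S_J$ and Lemma \ref{lem:5.1}.1, Lemma \ref{lem:2.1} applies to $F$ and each $\mc T^n$.

Our main object is the diagram
\[
\mc Z_J=\mc C_J/\mc T_J^\infty.
\]
Since $\mc T^0_J=\mc C_J$, it has a finite filtration with subquotients $\mc T^n_J/\mc T^{n+1}_J$.

In the next two proofs we use the following observation. A dg category whose cohomology is concentrated in degree 0 is connected to its $H^0$ by a functorial chain of quasi-equivalences. So, to identify a diagram of categories with a diagram of algebras, it suffices to find an $\Omega$-stable set of generators with the right morphisms in degree 0 and none in other degrees.

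\begin{prop}\label{prop:5.2}
The diagram $J\mapsto H_J$ is a retract of the diagram $J\mapsto\mc Z_J$.
\end{prop}
\emph{Proof.}
Let $V\subset X$ be a nonempty finite intersection of open half-spaces bounded by walls, possibly $V=X$. For large $\mf a$, the group $\mathrm{Ext}^*_{\mc S_{\mf a}}(k_V,k_X)$ is the cohomology of the poset of cells in $V$. As $V$ is convex, this is $k$, in degree 0. Hence in $D^b(\mc S)$ we have
\[
\Hom^*(k_X,k_X)=k,\qquad\Hom^*(k_{X\setminus V},k_X)=0.
\]
Lemmas \ref{lem:2.1} and \ref{lem:5.1}.2 now give
\begin{equation}\label{eq:5.1}
\Hom^*_{\mc Z_J}(Fk_X,Fk_X)=H_J,\qquad\Hom^*_{\mc Z_J}(Fk_{X\setminus V},Fk_X)=0.
\end{equation}
Composition in the first group is the opposite of the multiplication in $H_J$, just as for the free left module of rank one. So the thick subcategory generated by $Fk_X$ is Morita equivalent to $H_J$, naturally in $J$.

The sheaves $k_V$, with $V$ the open star of a cell, are projective generators of $\mc S_{\mf a}$. Because $k$ is regular and the poset of cells is finite, they generate $D^b(\mc S_{\mf a})$. Therefore $\mc Z_J$ is generated by $Fk_X$ together with the objects $Fk_{X\setminus V}$. Let $\mc K_J$ be the thick subcategory generated by the latter. The $\mc K_J$ form an $\Omega$-equivariant subdiagram. By \eqref{eq:5.1} the composite
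\[
H_J\longrightarrow\mc Z_J\longrightarrow\mc Z_J/\mc K_J
\]
is fully faithful. Its image generates, so it is a Morita equivalence. $\qquad\Box$

\begin{prop}\label{prop:5.3}
The diagram $J\mapsto\mc T^n_J/\mc T^{n+1}_J$ is Morita equivalent to the diagram $J\mapsto B^n_J$.
\end{prop}
\emph{Proof.}
For $G\in\mc S$ we put
\[
\Sec(G)=\colim\nolimits_{\mf a}\bigoplus\nolimits_fG(f)\ \subset\ \prod\nolimits_{x\in P^n}G_x,
\]
where $f$ runs over the cells of $\mf a$ of codimension $n$. This is an exact functor to $A^n$-modules, and it kills $\mc S^{n+1}$.

For fixed $\mf a$, the cells of codimension $n$ are open in the union of the cells of codimension $\geq n$. So the analogue of $\mc T^n/\mc T^{n+1}$ for $\mc S_{\mf a}$ is a product of copies of the perfect complexes over $k$, one for every such cell. Passing to the colimit, we find that $\mc T^n/\mc T^{n+1}$ is generated by the sheaves $k_f$, and that for $G\in\mc S^n$
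\[
\Hom^*_{\mc T^n/\mc T^{n+1}}(k_f,G)=1_f\,\Sec(G),\qquad\text{in degree }0.
\]
Thus the $Fk_f$ generate $\mc T^n_J/\mc T^{n+1}_J$. By Lemma \ref{lem:2.1} the morphisms from $Fk_f$ to $Fk_{f'}$ are concentrated in degree 0, and they equal $\colim_{\Lambda\subset W_J}1_f\Sec(M_\Lambda k_{f'})$.

We describe this module by matrices. The stalk of $M_\Lambda k_{f'}$ at $x\in P^n$ is the sum of the $H_\Lambda(x,y)$ with $y\subset f'$. So an element of $\Sec(M_\Lambda k_{f'})$ is a matrix whose columns outside $f'$ are zero. By Lemma \ref{lem:5.1}.2, $\Sec(M_\Lambda k_X)=A^n[H_\Lambda]$. The map $k_X\to k_{\overline{f'}}$ is surjective, and $k_{f'}\to k_{\overline{f'}}$ is an isomorphism modulo $\mc S^{n+1}$. Hence we get a surjection
\[
\Sec(M_\Lambda k_X)\longrightarrow\Sec(M_\Lambda k_{f'}),
\]
and on matrices it is right multiplication by $1_{f'}$. We conclude that
\[
\Hom^*(Fk_f,Fk_{f'})=1_fB^n_J1_{f'}.
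\]
Composition can be computed on the stalks at the faces in $P^n$, where it is matrix multiplication. So the $Fk_f$ span the same category as the projective modules $B^n_J1_f$, and these generate the perfect complexes over $B^n_J$. Everything is natural in $J$ and $\Omega$-equivariant. $\qquad\Box$
\\[2mm]

\noindent\emph{Proof of Theorem \ref{thm:1.1}.}
Let $E$ be $KH(-\otimes^L_kR)$ for part 1 and $K(-\otimes^L_kR)$ for part 2. Every $N_\Delta$ is a subgroup of the CAT(0)-group $\Gamma$. By Theorem \ref{thm:2.3}, combined with Lemma \ref{lem:4.3} in the second case, all the maps \eqref{eq:4.2} are equivalences. By Propositions \ref{prop:4.2} and \ref{prop:5.3} the diagrams $\mc T^n_\bullet/\mc T^{n+1}_\bullet$ assemble, for all $n$. As the filtration is finite, $\mc Z_\bullet$ assembles. By Proposition \ref{prop:5.2} so does $H_\bullet$. $\qquad\Box$

\section{Parameter deformations}

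Theorem \ref{thm:1.1} reduces questions about the dependence on $q$ to finite dimensional algebras, where rigidity is classical. First we record what it says in low degrees.

\begin{cor}\label{cor:6.1}
Under the hypothesis of Theorem \ref{thm:1.1}.2, the negative $K$-groups of $\mc H_R(W,q)\rtimes\Omega$ vanish, and induction gives an isomorphism
\[
\colim_{(\Omega',J)\in\mc O_\Omega(\mc J)}K_0(\mc H_R(W_J,q)\rtimes\Omega')\cong K_0(\mc H_R(W,q)\rtimes\Omega).
\]
\end{cor}
\emph{Proof.}
The $K$-theory of a regular ring is connective. A homotopy colimit of connective spectra is connective, and its $\pi_0$ is the colimit of the groups $\pi_0$. $\qquad\Box$
\\[2mm]

In particular every finitely generated projective module is stably a difference of modules induced from the algebras $\mc H_R(W_J,q)\rtimes\Omega'$.
\\[2mm]

\noindent\emph{Proof of Corollary \ref{cor:1.2}.}
The algebras $\mc H(W_J,q)\rtimes\Omega'$ are semisimple by Maschke's argument. So Theorem \ref{thm:1.1}.2 applies, and part 1 is Corollary \ref{cor:6.1}.

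The labels for which all $\mc H(W_J,q)$ with $J\in\mc J$ are semisimple form a Zariski-open subset of a complex torus, and this subset contains $1$. Choose a path $(q^t)_{t\in[0,1]}$ in it from $1$ to $q$. The algebras $\mc H(W_J,q^t)\rtimes\Omega'$ form a bundle of semisimple algebras over $[0,1]$. By Tits' deformation theorem it is locally trivial, and hence trivial.

Let $k^{\mathrm{top}}$ denote connective topological $K$-theory. The Banach algebras of continuous sections of these bundles form a diagram over $\mc O_\Omega(\mc J)$. Evaluation at any $t$ is an objectwise equivalence for $k^{\mathrm{top}}$. Therefore
\begin{equation}\label{eq:6.1}
\hocolim k^{\mathrm{top}}(\mc H(W_J,q)\rtimes\Omega')\simeq\hocolim k^{\mathrm{top}}(\mh C[W_J\rtimes\Omega']).
\end{equation}
On finite dimensional semisimple complex algebras, the natural map $K\to k^{\mathrm{top}}$ is an isomorphism on $\pi_0$. By Suslin's theorem \cite{Sus} it is an equivalence modulo $m$. Both properties pass to homotopy colimits of connective spectra. Now apply Theorem \ref{thm:1.1}.2 for $q$ and for $1$, and use \eqref{eq:6.1}. $\qquad\Box$
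\\[2mm]

An affine Hecke algebra with positive labels is Noetherian and has finite global dimension \cite{OpSo}. So in that case Corollary \ref{cor:1.2} also determines the Grothendieck group of all finitely generated modules, which occurs in \cite[Section 3.2]{Sol1}, and shows that it does not depend on $q$.

\section{Examples and calculations}

We illustrate how Theorem \ref{thm:1.1} is used, both for ordinary and for exceptional labels. Let $R=\mh C$ and $\Omega=1$. For a finite dimensional complex algebra $A$ we have $KH_r(A)=K_0(A)\otimes K_r(\mh C)$, by nilinvariance. So there is a spectral sequence
\begin{equation}\label{eq:7.1}
E^2_{p,r}=H_p\big(\mc J;K_0(\mc H(W_\bullet,q))\otimes K_r(\mh C)\big)\ \Longrightarrow\ KH_{p+r}(\mc H(W,q)).
\end{equation}
When the $\mc H(W_J,q)$ with $J\in\mc J$ are semisimple, it converges to $K_*(\mc H(W,q))$.

Let $W$ be the triangle group with odd exponents $m_1,m_2,m_3\geq3$. It is infinite, it is not an amalgamated product, and it has only one label $q$. The poset $\mc J$ consists of the proper subsets of $S$. Its homology with coefficients in $K_0$ is that of the complex
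\begin{equation}\label{eq:7.2}
\mh Z\longrightarrow\bigoplus\nolimits_{|J|=1}K_0(\mc H(W_J,q))\longrightarrow\bigoplus\nolimits_{|J|=2}K_0(\mc H(W_J,q)),
\end{equation}
placed in degrees $2,1,0$. In each case below this homology is free and lies in degrees 0 and 1. Then \eqref{eq:7.1} degenerates. There is no extension problem, because both columns are free $K_*(\mh C)$-modules.

\begin{itemize}
\item \textbf{positive label}
\end{itemize}
The two reflections in a dihedral subgroup of order $2m_i$ induce the same split injection $\mh Z^2\to K_0(\mc H(W_J,q))$. Its cokernel has rank $(m_i-1)/2$. The multiplicity of the trivial representation splits off the cellular complex of a triangle from \eqref{eq:7.2}. What remains is the complex of a circle, together with the three cokernels in degree 0. Hence
\[
K_n(\mc H(W,q))\cong K_n(\mh C)^{(m_1+m_2+m_3+1)/2}\oplus K_{n-1}(\mh C).
\]
For type $\tilde A_2$, where all $m_i=3$, the multiplicities are 5 and 1. They agree with the ranks of the topological $K$-groups computed in \cite[Section 6.3]{Sol1}.

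\begin{itemize}
\item \textbf{type $\tilde A_2$, $q$ a primitive cube root of unity}
\end{itemize}
Now $\mc H(S_3,q)$ has only two simple modules. Their projective covers are induced from the two characters of $\mc H(S_2,q)$. So the cokernels disappear, and
\[
KH_n(\mc H(W,q))\cong K_n(\mh C)^2\oplus K_{n-1}(\mh C).
\]

\begin{itemize}
\item \textbf{type $\tilde A_2$, $q=-1$}
\end{itemize}
The algebra $\mc H(S_2,q)$ is local, and $\mc H(S_3,q)$ has two simple modules, of dimensions 1 and 2. The free modules span the cellular complex of a triangle inside \eqref{eq:7.2}. The quotient is $\mh Z^3$, in degree 0. Hence
\[
KH_n(\mc H(W,q))\cong K_n(\mh C)^4.
\]
Thus the answer does change at exceptional labels, and Theorem \ref{thm:1.1} shows that the finite parabolic subalgebras account for the entire change.

\end{document}
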